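\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Frozen regions for dimers in three and more dimensions]{Frozen regions for dimers in three and more dimensions: a Tangent Method approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the arctic phenomenon occurs for dimers on the cubic lattice. In a uniformly random domino tiling of a large Aztec octahedron, each of the twelve edges borders a region of macroscopic volume which is a perfect brickwork, with probability exponentially close to one. The same holds along the slanted edges of the Aztec pyramid, and we obtain frozen corners in every dimension. These models have no height function and no known exact solution. The proof rests on a boundary one-point function, which we estimate by comparing entropies. We also show that non-intersecting paths with arbitrary starting and ending points, in any dimension, are straight wherever their density is small.
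\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Random tilings of large domains often split into ordered and disordered parts. The prototype is the Aztec diamond, whose uniform domino tiling is a brickwork in four corner regions and is random inside the inscribed circle \cite{JPS,CEP}. In the plane, this \emph{arctic phenomenon} is well understood. Limit shapes obey a variational principle \cite{CKP} with an explicit surface tension \cite{KOS,KO}. For lozenge tilings one also knows the local statistics in general domains \cite{Ag2} and the height fluctuations in polygons \cite{Hu}. This theory is built on two consequences of planarity, the Kasteleyn determinant and the height function.

The \emph{tangent method} of Colomo and Sportiello \cite{CS} is a heuristic which needs less input. One draws the configuration as a family of paths, displaces the end of one path, and locates the frozen region from the price of this displacement, a \emph{boundary one-point function}. Di Francesco and Guitter \cite{DFG} found in this way the arctic curve of non-intersecting paths with arbitrary starting points. Aggarwal \cite{Ag1} made the method rigorous for square ice by monotone couplings, and the arctic curve of the domain-wall six-vertex model is now established for weights $0<a,b\le c$ \cite{SixV}. All these works concern planar, exactly solvable models.

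Does freezing survive without planarity and without solvability? The basic test case is the dimer model on $\Z^3$. Chandgotia, Sheffield and Wolfram \cite{CSW} proved a variational principle for it, and their simulations of Aztec octahedra and pyramids show brickwork near parts of the boundary. Their entropy function is not explicit, however, and the principle does not say whether a given region freezes. Explicit three-dimensional limit shapes are known for a different, large-multiplicity version of the model \cite{KW}, and an arctic surface has been studied numerically for cubic ice \cite{Ca}. To our knowledge, there has been no proof of a macroscopic frozen region for dimers on $\Z^d$, $d\geq3$, other than regions forced by the boundary.

In this paper we give such a proof. Consider a uniform domino tiling of the octahedron $|x_1|+|x_2|+|x_3|\le N$, with half-integer coordinates, and its edge $x_1=0$, $x_2+x_3=N$. Our main result is that there are constants $\eta,c,C>0$ such that
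\begin{equation}\label{main}
\begin{gathered}
\Prob(\text{the tiling deviates from the brickwork at }x)\le CN^C e^{-c\min(x_2,x_3)}\\
\text{whenever}\quad N-x_2-x_3\le\eta\min(x_2,x_3).
\end{gathered}
\end{equation}
Theorem \ref{mainthm} also covers the pyramid, and gives frozen corners for an octahedron in every dimension.

The mechanism is the following. A defect near the edge lies on a path that is squeezed against a face, where it has essentially two possible steps. So we must show that each step costs more than a factor $2$. This cost is controlled by the boundary one-point function of an auxiliary corner model. If that function were too small, the corner model would have entropy at most $\frac23\log2=0.462\ldots$ per dimer. Schrijver's permanent inequality shows that its entropy exceeds $0.47$.

Our tools are classical. Exchanging alternating paths between two matchings goes back at least to Heilmann and Lieb \cite{HL}. Its use together with symmetry to bound monomer correlations is due to C.~Kenyon, Randall and Sinclair \cite{KRS}, and inequalities close to Lemma \ref{product} appear in \cite{JSV}. We quote the permanent bounds of Bregman \cite{Br} and of Schrijver and Gurvits \cite{Sch,Gu}.

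The paper is organized as follows. Section \ref{model} defines the model and its paths, and states the main theorem. In Section \ref{switchsec} we bound the two-monomer function using reflection symmetry. Section \ref{onept} estimates the boundary one-point function, and Section \ref{freezesec} completes the proof. In Section \ref{tangentsec} we turn to paths with arbitrary starting points, and prove an inequality behind the straight-line assumption of the tangent method. Section \ref{conclusec} lists what remains open.

Throughout, $c$ and $C$ denote positive constants which depend only on the dimension, unless stated otherwise, and may change from line to line.

\section{Definition of the model}\label{model}

\subsection{Aztec octahedra and pyramids}

Fix integers $2\le k\le d$. We work on the lattice $(\Z+\frac12)^k\times\Z^{d-k}$, with unit vectors $e_1,\dots,e_d$ and nearest-neighbor edges. For $N\ge2$ in $\frac k2+\Z$, the \emph{Aztec octahedron} is the set of sites
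\[
A_N=\{x:\ |x_1|+\dots+|x_d|\le N\}.
\]
For $d=3$ and $k=2$, the \emph{Aztec pyramid} is $P_N=A_N\cap\{x_3\ge0\}$. We write $G$ for either region. A domino tiling of $G$ is a perfect matching of the induced graph, and $\Prob$ is the uniform measure on tilings. Tilings exist, because each non-empty section of $G$ at fixed $x_3,\dots,x_d$ is an Aztec diamond.

Let $\sigma(x)=x_1+\dots+x_d$. A site is \emph{black} if $\sigma(x)-N$ is even, and \emph{white} otherwise. For $i\le k$, the reflection $\theta_i:x_i\mapsto-x_i$ preserves $G$ and exchanges the colors. We define the \emph{chamber} and the set of \emph{mirror sites} by
\[
Q=\{x:\ x_1,\dots,x_k>0\},\qquad D=\{x\in G:\ |x_i|=\tfrac12\text{ for some }i\le k\}.
\]
In $Q$, the numbers $\sum|x_i|$ and $\sigma(x)$ differ by an even integer. So white sites of $G\cap Q$ satisfy $\sum|x_i|\le N-1$, and
\begin{equation}\label{white}
\text{every neighbor of a white site of $G\cap Q$ belongs to $G$.}
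\end{equation}
For the pyramid, \eqref{white} refers to the neighbors with $x_3\ge0$.

\subsection{Path formulation}

A \emph{brick} is a dimer $\{b,b-e_1\}$ with $b$ black. A black site is \emph{occupied} if it is not covered by a brick. Suppose that $b$ is occupied and matched with $w$, and that $b'=w+e_1$ lies in $G$. Then $b'$ is occupied too, and we draw a step $b\to b'$. This turns the tiling into non-intersecting directed paths with steps
\begin{equation}\label{steps}
2e_1,\qquad e_1\pm e_i\quad(2\le i\le d).
\end{equation}
Each step raises $x_1$ by $1$ or $2$, and raises $\sigma$ by $0$ or $2$. For $d=2$ these are the usual Schr\"oder paths of the Aztec diamond.

\subsection{The frozen regions}

We treat two settings together, one for edges and one for vertices:
\begin{itemize}
\item[(E)] $d=3$, $G$ is $A_N$ (with $k=2$ or $3$) or $P_N$, and $J=\{2,3\}$;
\item[(V)] $d\ge2$, $k=2$, $G=A_N$, and $J=\{2\}$.
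\end{itemize}
We set $q=|J|$, $\ell(x)=\min_{j\in J}x_j$, and
\[
F(\eta)=\Big\{x\in G:\ \ell(x)>0,\ \ N-\sum_{j\in J}x_j\le\eta\,\ell(x)\Big\}.
\]

\begin{thm}\label{mainthm}
In both settings there are $\eta,c,C>0$, depending only on $d$, such that for all $N$ and all $x\in F(\eta)$,
\[
\Prob(x\text{ is not covered by a brick})\le CN^Ce^{-c\,\ell(x)}.
\]
\end{thm}

The set $F(\eta)\cap\{\ell\ge N/3\}$ has of order $N^d$ sites. By a union bound, it is entirely covered by bricks with probability at least $1-Ce^{-cN}$. With probability tending to one, the brickwork extends to all sites of $F(\eta)$ with $\ell\ge C\log N$.

By symmetry, (E) applies to all twelve edges of the octahedron with $k=3$, to eight edges when $k=2$, and to the four slanted edges of the pyramid. Setting (V) gives frozen neighborhoods of the four vertices $\pm Ne_1$, $\pm Ne_2$.

\begin{remark}
This freezing is not forced by the boundary, since $G$ has a tiling with all dimers parallel to $e_2$. Nor is the whole of $G$ frozen. Tiling the Aztec diamond sections independently gives at least $e^{cN^d}$ tilings, so a typical tiling differs from any fixed one on a positive fraction of the sites.
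\end{remark}

\section{Switching and the two-monomer function}\label{switchsec}

\subsection{A product inequality}

In this subsection $G$ is any finite bipartite graph with a perfect matching and with positive edge weights $\nu$. Outside this subsection and Section \ref{tangentsec}, all weights equal $1$. Let $Z(G)$ be the weighted number of perfect matchings. For $b$ black and $w$ white, the \emph{two-monomer function} is
\[
M_G(b,w)=\frac{Z(G-b-w)}{Z(G)}.
\]
If $e=bw$ is an edge, then $\nu(e)M_G(b,w)$ is the probability of $e$.

We shall use one operation repeatedly. Let $\pi_1,\pi_2$ be two matchings, and let $v$ be covered by $\pi_2$ but not by $\pi_1$. The component of $v$ in their symmetric difference is a path, whose first edge is in $\pi_2$. Its other end either has the color of $v$ and is covered by $\pi_1$ only, or has the opposite color and is covered by $\pi_2$ only. To \emph{switch from $v$} is to exchange the edges of $\pi_1$ and $\pi_2$ along this path. This preserves the product of the weights, and is undone by switching from $v$ again.

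\begin{lemma}\label{product}
For every edge $e=b'w'$, every black $b$ and every white $w$,
\[
M_G(b,w')\,\nu(e)\,M_G(b',w)\le M_G(b,w).
\]
If $b\ne b'$ and $w\ne w'$, the right side may be multiplied by the probability that $e\in\Gamma$. Here $\Gamma$ is the path from $b$ to $w$ in the union of independent random perfect matchings of $G$ and of $G-b-w$.
\end{lemma}

\begin{proof}
If $b=b'$ or $w=w'$, we use $\nu(e)M_G(b',w')\le1$. Otherwise, take perfect matchings $\pi_1$ of $G-b-w'$ and $\pi_2$ of $G-b'-w$. Their symmetric difference contains two paths. The one from $w'$ ends at $w$ or at $b$, and the one from $b'$ ends at the other of these vertices.

Switch from $w'$ and add $e$ to the second matching. In either case we get one perfect matching of $G$ and one of $G-b-w$, and the two paths are joined by $e$ into a path from $b$ to $w$. Exactly one of the new matchings contains $e$. Removing $e$ from it and switching from $w'$ recovers $(\pi_1,\pi_2)$. The map is thus injective, and it multiplies the weight by $\nu(e)$.
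\end{proof}

\subsection{Reflections and a maximum principle}

\begin{lemma}\label{mirror}
Let $G$ be an unweighted finite bipartite graph with a perfect matching, and $U$ a set of vertices. Suppose that for each white $w\in U$ there is a color-exchanging automorphism $\theta$ with $\theta U=U$ and $\theta w$ adjacent to $w$. Then $M_G(b,w)\le1$ for all $b,w\in U$.
\end{lemma}

\begin{proof}
Let the maximum $m$ of $M_G$ over $U$ be attained at $(b,w)$. Lemma \ref{product} for the edge $\{\theta w,w\}$ gives
\[
m^2=M_G(b,w)\,M_G(\theta w,\theta b)\le M_G(b,\theta b)\le m.\qedhere
\]
\end{proof}

We return to the regions of Section \ref{model}. The lemma applies with $U=D$ and the reflections $\theta_i$. We now extend its bound to the white sites of the chamber.

\begin{thm}\label{maxprinciple}
For every black $b_0\in D$ and every white $w\in G\cap(Q\cup D)$,
\[
M_G(b_0,w)\le1+2d\,|D|.
\]
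\end{thm}

\begin{proof}
We may assume $w\notin D$. Let $T$ be the product of two long even cycles, in the directions $e_1$ and $e_2$, with the projections of $G$ on the other axes. It contains $G$ as an induced subgraph, and it is tiled by bricks. Lemma \ref{mirror}, with $U=T$ and the translation by $e_1$, gives $M_T\le1$. By \eqref{white}, the white sites of $G\cap Q$ have the same neighbors in $T$ as in $G$.

Take perfect matchings $\pi_1$ of $G-b_0-w$ and $\pi_2$ of $T$, and follow the alternating path from $w$. At a white site of $Q\setminus D$, the $\pi_2$-edge leads to a black site of $G\cap Q$. Unless this site is $b_0$, its $\pi_1$-edge leads to a white site of $G\cap(Q\cup D)$. So the path either ends at $b_0$ or reaches a first white site $v\in D$, and up to that point it stays in $G$.

In the first case, switching gives perfect matchings of $G$ and of $T-b_0-w$. In the second case, delete the edge $vb'$ of $\pi_2$ at $v$, and then switch from $w$. This gives perfect matchings of $G-b_0-v$ and of $T-b'-w$. The operation can be reversed once $v$ and $b'$ are known. Hence
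\[
M_G(b_0,w)\le M_T(b_0,w)+\sum_{v\in D}\ \sum_{b'\sim v}M_G(b_0,v)\,M_T(b',w),
\]
where $v$ is white. Every factor on the right is at most $1$.
\end{proof}

\section{The boundary one-point function}\label{onept}

\subsection{The corner model}

For even $n$, let
\[
\Delta_n=\{x\in\Z_{\ge0}^d:\ \sigma(x)\le n\},\qquad g(x)=\min_i x_i,\qquad \partial\Delta_n=\{x\in\Delta_n:\ g(x)=0\}.
\]
We call $\sigma(x)$ the \emph{level} of $x$, and color the even levels black. The number of black sites is $B_n=n^d/(2\,d!)+O(n^{d-1})$.

A matching of $\Delta_n$ is \emph{free} if it covers every site outside $\partial\Delta_n$. Let $Y_n$ be the number of free matchings. The bricks form one of them, so $Y_n\ge1$. For a set $S$ of black sites, let $Y_n(S)$ be the number of matchings of $\Delta_n-S$ which cover every site outside $S\cup\partial\Delta_n$. The \emph{one-point function} is
\[
H_n(s)=\frac{Y_n(\{s\})}{Y_n}.
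\]
It is invariant under permutations of the coordinates, and $H_n(s)\le1$ for $s\in\partial\Delta_n$.

\begin{lemma}\label{negcorr}
If $a\le n$ are even and $S\subset\Delta_a$ is a set of black sites, then
\[
Y_a(S)\le Y_n(S)\le Y_n\prod_{s\in S}H_n(s).
\]
\end{lemma}

\begin{proof}
For the first inequality, add the bricks $\{w,w+e_1\}$ for all white $w\in\Delta_n\setminus\Delta_a$. The black sites of $\Delta_n\setminus\Delta_a$ left uncovered have $x_1=0$.

The second follows by induction from $Y_n(S)\,Y_n\le Y_n(S\setminus\{s\})\,Y_n(\{s\})$, for $s\in S$. Take a pair $(\pi_1,\pi_2)$ counted on the left. If $\pi_2$ does not cover $s$, then $s\in\partial\Delta_n$ and the pair is also counted on the right. Otherwise, switch from $s$. The other end of the path is black and covered by $\pi_1$ only, or white and covered by $\pi_2$ only, so it lies in $\partial\Delta_n\setminus S$. The new pair is therefore counted on the right, and the map is injective.
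\end{proof}

\subsection{A lower bound on the entropy}

Put $\beta(p)=-p\log p+(1-p)\log(1-p)$. The Schrijver--Gurvits inequality \cite{Sch,Gu} states the following. If numbers $p_e\ge0$ on the edges of a finite bipartite graph sum to $1$ at each vertex, then the graph has at least $\exp\sum_e\beta(p_e)$ perfect matchings.

We need a variant. Suppose that the sums equal $1$ outside a set $X$ of vertices, and are at most $1$ on $X$. If $Y$ is the number of matchings which cover every vertex outside $X$, then
\begin{equation}\label{bethe}
\log Y\ge\sum_e\beta(p_e)-|X|.
\end{equation}
Indeed, take two copies of the graph with opposite colorings, and join the two copies of each vertex of $X$ by an edge carrying the missing mass. The new graph has at most $Y^2$ perfect matchings, and $\beta\ge-1$.

\begin{thm}\label{lower}
For $d=3$ and all large even $n$, we have $\log Y_n\ge0.47\,B_n$.
\end{thm}

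\begin{proof}
To the edge from $x$ to $x+e_i$ we assign
\[
p=\frac{n-\sigma(x)}{3(2n+1)}+\mathbf 1_{\{x\text{ white}\}}\,\frac{\sigma(x)-x_i}{2n+1}.
\]
Consider the six lattice edges at a site $y\in\Delta_n$ of level $r$. The first term contributes $(2n-2r+1)/(2n+1)$ in total. The second is present on three of the edges, and contributes $\sum_i(r-y_i)/(2n+1)=2r/(2n+1)$. So the sum is $1$. The edges going above level $n$ have $p=0$, and those leaving $\Z^3_{\ge0}$ have $p\ge0$. Thus \eqref{bethe} applies with $X=\partial\Delta_n$.

Let $(\xi_0,\xi_1,\xi_2,\xi_3)$ be uniform on the simplex $\xi_i\ge0$, $\sum\xi_i=1$. Passing to the limit in the Riemann sums, we get
\[
\liminf_{n\to\infty}\frac{\log Y_n}{B_n}\ge3\,\E\beta(p_-)+3\,\E\beta(p_+),\qquad p_-=\frac{\xi_0}6,\quad p_+=\frac{\xi_0}6+\frac{\xi_2+\xi_3}2.
\]
We have $\E\xi_i=\frac14$, $\E\xi_i^2=\frac1{10}$ and $\E\xi_i\xi_j=\frac1{20}$ for $i\neq j$. The first two moments $(m_1,m_2)$ are therefore $(\frac1{24},\frac1{360})$ for $p_-$ and $(\frac7{24},\frac{17}{180})$ for $p_+$.

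Jensen's inequality for the law biased by $p$ gives $\E[-p\log p]\ge m_1\log(m_1/m_2)$. Moreover $(1-p)\log(1-p)\ge-p+p^2/2$. The lower limit is thus at least
\[
\frac18\log15+\frac78\log\frac{105}{34}-\frac{41}{48}=0.4709\ldots\qedhere
\]
\end{proof}

\subsection{Adding a slab}

Next we show that a small one-point function limits the growth of $Y_n$. In the two settings of Theorem \ref{mainthm}, define
\[
f=\tfrac23\log2\quad(d=3,\ q=2),\qquad\qquad f=\tfrac1d\log d!\quad(q=1).
\]

\begin{thm}\label{slab}
Let $0<\eps\le\frac16$. Let $a\le n<n'$ be even, with $n'-a\le3\eps n$ and $n$ large enough in terms of $\eps$. If $H_n(s)\le q^{g(s)}e^{\eps n}$ for every site $s$ of level $a$, then
\[
\log Y_{n'}-\log Y_n\le\Big(f+C\eps\log\frac1\eps\Big)(B_{n'}-B_a).
\]
\end{thm}

\begin{proof}
The \emph{slab} $\Delta_{n'}\setminus\Delta_a$ consists of $t=(n'-a)/2$ layers, each made of a white level and the black level above it. Its number of black sites $V=B_{n'}-B_a$ is of order $tn^{d-1}$. Call a dimer \emph{flat} if its black end has the higher level, and \emph{rising} otherwise. Flat dimers stay within a layer, while rising dimers go from one layer to the next.

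Given a free matching of $\Delta_{n'}$, let $\omega$ be the set of its dimers which meet the slab, and $S(\omega)$ the set of sites of level $a$ which they cover. In each layer, the numbers of black and white sites differ by $O(n^{d-2})$, and $O(n^{d-2})$ sites may be uncovered. So the numbers of rising dimers entering and leaving a layer differ by $O(n^{d-2})$. None leaves the top layer, so at most $Ctn^{d-2}$ enter any layer. It follows that
\[
|S(\omega)|\le CV/n,\qquad\#\{\text{rising dimers of }\omega\}\le Ct^2n^{d-2}\le C\eps V.
\]
By Lemma \ref{negcorr} and the hypothesis,
\begin{equation}\label{cut}
Y_{n'}\le\sum_\omega Y_a(S(\omega))\le Y_n\,e^{C\eps V}\sum_\omega\ \prod_{s\in S(\omega)}q^{g(s)}.
\end{equation}
The rising dimers and the uncovered sites of the slab can be chosen in at most $\exp(C\eps\log(1/\eps)V)$ ways. We fix them, and sum over the flat dimers.

Suppose $q=1$. The flat dimers form a perfect matching of a bipartite graph with at most $V$ black vertices, each of degree at most $d$. Bregman's theorem \cite{Br} bounds the number of perfect matchings by $\prod_b(\deg(b)!)^{1/\deg(b)}$, which is at most $e^{fV}$. This settles the case $q=1$.

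Now let $d=3$ and $q=2$. The function $g$ vanishes at uncovered sites, and at the black sites of the slab which are not of the form $w+e_1$. Hence
\[
\sum_{s\in S(\omega)}g(s)=\sum_{bw\in\omega}\big(g(b)-g(w)\big)-\sum_{w}\big(g(w+e_1)-g(w)\big),
\]
where the last sum runs over the white sites of the slab. That sum counts those with $w_1<\min(w_2,w_3)$, so it equals $V/3+O(tn)$. Give a dimer $bw$ the weight $2^{g(b)-g(w)}$. Rising dimers have weight at most $1$. A flat dimer $\{w,w+e_i\}$ has weight $2$ if $w_i$ is strictly smaller than the other two coordinates, and weight $1$ otherwise.

Choose the flat partners of the white sites one at a time, in order of decreasing $g$. Call $w$ \emph{regular} if one coordinate $w_i$ is smaller by at least $2$ than both others. In that case the other two white sites in the layer adjacent to $b=w+e_i$ are the $b-e_j$, $j\ne i$. They have $g=w_i+1$, so they were treated before $w$. If $b$ still needs a partner, then $w$ must take it, with weight $2$. If not, $w$ has at most two choices, each of weight $1$. Either way the choices at $w$ have total weight at most $2$.

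At each of the $O(tn)$ other white sites, the total weight is at most $4$. The weighted sum over flat dimers is therefore at most $2^{V+O(tn)}$. So the products in \eqref{cut} sum to at most $2^{2V/3+O(tn)}$ for each choice that we fixed. Since $tn\le CV/n$, the theorem follows.
\end{proof}

\subsection{The one-point function is large}

\begin{thm}\label{large}
In both settings there is $\eps\in(0,\frac16]$ with the following property. For every large $L$, there are an even $n\in[\eps L,L]$ and a black site $s\in\Delta_n$ such that
\[
\sigma(s)\le(1-\eps^2)n,\qquad H_n(s)>q^{g(s)}e^{\eps n}.
\]
\end{thm}

\begin{proof}
Take $\eps$ small, and suppose that the conclusion fails for some $L$ which is large in terms of $\eps$. For even $n\in[\eps L,L]$, let $a$ and $n'$ be the largest even integers not exceeding $(1-\eps^2)n$ and $(1+\eps)n$ respectively. Theorem \ref{slab} applies, and $B_{n'}-B_a\le(1+C\eps)(B_{n'}-B_n)$.

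Start from the least even $n_0\ge\eps L$, for which $\log Y_{n_0}\le C\eps^dL^d$. Iterate $n\mapsto n'$ as long as $n'\le L$. We arrive at some $n\in[L/2,L]$ with
\begin{equation}\label{upper}
\log Y_n\le\Big(f+C\eps\log\frac1\eps\Big)B_n.
\end{equation}
If $q=2$, then $f<0.463$, and for small $\eps$ this contradicts Theorem \ref{lower}.

If $q=1$, take the value of $a$ attached to this $n$, and sum over all subsets $S$ of level $a$. Lemma \ref{negcorr} gives
\[
\sum_SY_a(S)\le Y_n\,(1+e^{\eps n})^{Cn^{d-1}}\le Y_n\,e^{C\eps n^d}.
\]
We bound the left side from below by \eqref{bethe} on $\Delta_a$, with $p_e=1/(2d)$ and with $X$ the union of $\partial\Delta_a$ and level $a$. Together with \eqref{upper}, this yields
\[
2d\,\beta\Big(\frac1{2d}\Big)\le f+C\eps\log\frac1\eps.
\]
On the other hand,
\[
2d\,\beta\Big(\frac1{2d}\Big)=\log(2d)-(2d-1)\log\Big(1+\frac1{2d-1}\Big)>\log\frac{2d}e\ge f.
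\]
The last step is $d!\le(2d/e)^d$. This holds for $d=2$, and follows by induction because $\frac2e(1+\frac1d)^d>1$. For small $\eps$ we again have a contradiction.
\end{proof}

\section{Freezing}\label{freezesec}

\subsection{Comparison with the corner model}

We place a translate of $\Delta_n$ in the chamber, with its top level on or beyond the plane $\sigma=N$. Its one-point function then controls the two-monomer function of $G$.

\begin{thm}\label{compare}
Let $n$ be even and let $o\in Q$ be a black lattice site with $\sigma(o)+n\ge N$. For the pyramid, assume also $o_3\ge0$. Let $s\in\Delta_n\setminus\partial\Delta_n$ be black, and suppose that $w=o+s-e_1$ lies in $G$. Then for every black $b_0\in D$,
\[
M_G(b_0,w)\,H_n(s)\le CN^{2d}.
\]
\end{thm}

\begin{proof}
Write $\Delta=o+\Delta_n\subset Q$, $\partial\Delta=o+\partial\Delta_n$ and $b=o+s$. Note that $w\in\Delta$ and $D\cap\Delta\subset\partial\Delta$. Take a perfect matching $\pi_1$ of $G-b_0-w$, and a matching $\pi_2$ of $\Delta-b$ counted by $Y_n(\{s\})$. Follow the alternating path from $w$. If $\pi_2$ does not cover $w$, the path is reduced to $w$.

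The white sites of the path lie in $G$. Each black site of the path is reached by a $\pi_2$-edge from a white site of $G\cap\Delta$. It therefore differs from $b$, and it lies in $G$ by \eqref{white}. So the path ends either at $b_0$, which is then in $\partial\Delta$, or at a white site $v\in G$ not covered by $\pi_2$.

If $v\in\Delta$, then $v\in\partial\Delta$. If $v\notin\Delta$, we use $\sigma(v)\le N\le\sigma(o)+n$ to see that the last edge leaves $\Delta$ through a face $x_i=o_i$. Its black end is then in $\partial\Delta$, and is the only neighbor of $v$ in $\Delta$. In both cases $v\in Q\cup D$.

Switch along the path. In the second matching, delete the last edge if it leaves $\Delta$, and add the edge $bw$. This gives a free matching of $\Delta$. The first matching has become a perfect matching of $G$ or of $G-b_0-v$. All these steps can be reversed, so
\[
Z(G-b_0-w)\,Y_n(\{s\})\le\Big(Z(G)+\sum_vZ(G-b_0-v)\Big)Y_n,
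\]
where $v$ runs over the white sites of $G\cap(Q\cup D)$. We conclude by Theorem \ref{maxprinciple}.
\end{proof}

\subsection{No path crosses the mirror}

We first prove Theorem \ref{mainthm} for a black site $b_0\in F(\eta)$ with $|x_1(b_0)|=\frac12$. Put $\ell=\ell(b_0)$. We may assume that $\ell$ is large, by increasing $C$.

Let $\tau(x)=x_1+\sum_{j\in J}x_j$, so that $\tau\le N$ on $G$. Each step in \eqref{steps} raises $\tau$ by $0$, $1$ or $2$. Exactly $q$ of them preserve $\tau$, namely the $e_1-e_j$ with $j\in J$. The coordinates of $b_0$ outside $J$ have absolute values summing to at most $\eta\ell$, whence
\begin{equation}\label{near}
N-\sigma(b_0)\le2\eta\ell,\qquad N-\tau(b_0)\le2\eta\ell.
\end{equation}

Apply Theorem \ref{large} with $L=\ell/4$ to obtain $\eps$, $n$ and $s$. After permuting coordinates, we may assume $s_1=g(s)$. Since $H_n(s)>1$, the site $s$ is not in $\partial\Delta_n$, and $1\le s_1\le n/2$.

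Suppose that $b_0$ is occupied. Follow its path $b_0\to b_1\to\dots\to b_m$ up to the first $m$ with $x_1(b_m)\ge s_1+\frac12$. Then $1\le m\le s_1+1\le n$, and the coordinates in $J$ stay positive along the way. The path cannot stop earlier. Indeed, each white partner $w$ met on the way either has $x_1=-\frac12$, so that $w+e_1=\theta_1w\in G$, or lies in $Q$, where \eqref{white} applies.

Fix a possible path $\gamma=(b_0,\dots,b_m)$. In a tiling that contains it, $b_{i-1}$ is matched with $b_i-e_1$ for $1\le i\le m$. Replace these $m$ dimers by the bricks at $b_1,\dots,b_{m-1}$. This is injective and uncovers exactly $b_0$ and $b_m-e_1$. Thus
\[
\Prob(\gamma)\le M_G(b_0,b_m-e_1).
\]
Now set $o=b_m-s$. This site is black, with $o_1\ge\frac12$ and $o_j\ge\ell-2n>0$ for $j\in J$. As $\sigma$ does not decrease along $\gamma$, \eqref{near} gives
\[
\sigma(o)+n\ge\sigma(b_0)+\eps^2n\ge N-2\eta\ell+\eps^3\ell/4\ge N,
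\]
provided $\eta\le\eps^3/8$. Theorems \ref{compare} and \ref{large} then yield
\begin{equation}\label{onepath}
\Prob(\gamma)\le CN^{2d}\,q^{-s_1}e^{-\eps n}.
\end{equation}

It remains to count the paths. By \eqref{near}, at most $2\eta\ell$ steps of $\gamma$ change $\tau$. Weight each such step by $\lambda=\eps/(8d)$. The number of possible paths with $m$ steps is then at most
\[
\lambda^{-2\eta\ell}(q+2d\lambda)^m\le\lambda^{-2\eta\ell}\,q^{s_1+1}e^{\eps n/4}.
\]
Since $n\ge\eps\ell/4$, we can choose $\eta$, depending only on $\eps$ and $d$, so that $\lambda^{-2\eta\ell}\le e^{\eps n/4}$. The factor $q^{s_1}$ cancels against \eqref{onepath}. Summing over $\gamma$ and $m$, we obtain
\begin{equation}\label{mirrorbound}
\Prob(b_0\text{ is occupied})\le CN^{2d+1}e^{-\eps^2\ell(b_0)/8}.
\end{equation}

\subsection{End of the proof of Theorem \ref{mainthm}}

Let $\eta_0\le1$ be the constant just chosen, and take $\eta=\eta_0/4$. If $x\in F(\eta)$ is white, then $x+e_1$ lies in $G$, by \eqref{white} or because $x_1<0$. It is a black site of $F(\eta)$ with the same value of $\ell$. So it suffices to treat black sites.

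Let $x\in F(\eta)$ be black and occupied, and note that $|x_1|\le\eta\ell(x)$. If $x_1\le-\frac32$, its partner $w$ has $w_1<0$. Then $w+e_1\in G$, and the path continues forward. If $x_1\ge\frac32$, then $x-e_1\in G$ is matched with another black site. That site is occupied, and the path continues backward.

Repeating this, we reach an occupied site $b_0$ with $|x_1(b_0)|=\frac12$ in at most $\eta\ell(x)$ steps. Each step changes at most one coordinate in $J$, by one unit. Hence $\ell(b_0)\ge\ell(x)/2$ and $b_0\in F(4\eta)=F(\eta_0)$. A union bound over $b_0$ in \eqref{mirrorbound} completes the proof. \qed

\section{Paths with arbitrary starting points}\label{tangentsec}

The tangent method assumes that a path which is away from the others behaves like a free path. Lemma \ref{product} gives a quantitative form of this assumption, with no symmetry or planarity.

Consider a finite acyclic directed graph with positive weights $\nu$ on its arcs, and two disjoint vertex sets $O$ and $E$ of the same size. A configuration is a family of vertex-disjoint directed paths joining the points of $O$ to those of $E$, in any order. We assume that one exists, and pick it with probability proportional to the product of its weights. Let $\rho(v)$ be the probability that $v$ is visited, and put
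\[
\kappa(v)=\frac{1-\rho(v)}{1+\rho(v)}.
\]

\begin{thm}\label{tangent}
Let $x\ne y$, and let $\mathcal A$ be any set of directed paths from $x$ to $y$. Let $\Prob(\mathcal A)$ be the probability that the configuration contains a member of $\mathcal A$ as a subpath. Then
\[
\Prob(\mathcal A)\sum_{\gamma:x\to y}\nu(\gamma)\prod_{v\in\gamma}\kappa(v)\ \le\ \sum_{\gamma\in\mathcal A}\nu(\gamma).
\]
\end{thm}

\begin{proof}
Since $\kappa=0$ on $O\cup E$, we may assume $x,y\notin O\cup E$. Take a white vertex $v^\circ$ for each $v\notin O$, and a black vertex $v^\bullet$ for each $v\notin E$. Join $v^\bullet$ to $v^\circ$ with weight $1$, and $v^\bullet$ to $z^\circ$ with weight $\nu(v,z)$ for each arc $v\to z$, whenever these vertices exist. Perfect matchings correspond to configurations, the edge $v^\bullet v^\circ$ meaning that $v$ is not visited.

Let $M$ be the two-monomer function of this graph. Put $u(v)=M(v^\bullet,x^\circ)$ for $v\notin O\cup E$, and $u(v)=0$ otherwise. Then $u(x)=1-\rho(x)\ge\kappa(x)$. For $z\notin O\cup E\cup\{x\}$, apply Lemma \ref{product} with $b=z^\bullet$, $w=x^\circ$ and $e=v^\bullet z^\circ$. Summing over the arcs $v\to z$ gives
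\[
(1-\rho(z))\sum_{v\to z}\nu(v,z)\,u(v)\le u(z)\,\E\,\#\{v\neq z:\ v^\bullet z^\circ\in\Gamma\}.
\]
The first edge of $\Gamma$ belongs to the perfect matching of the whole graph, so it is $z^\bullet z^\circ$ with probability $1-\rho(z)$. In that case the count on the right is at most $1$, and otherwise it is at most $2$. Its mean is thus at most $1+\rho(z)$. Therefore $u(z)\ge\kappa(z)\sum_{v\to z}\nu(v,z)u(v)$. Iterating, we get
\[
u(y)\ge\sum_{\gamma:x\to y}\nu(\gamma)\prod_{v\in\gamma}\kappa(v).
\]

On the other hand, erasing a subpath $\gamma$ from $x$ to $y$ uncovers exactly $x^\bullet$ and $y^\circ$. Hence $\Prob(\mathcal A)\le M(x^\bullet,y^\circ)\sum_{\gamma\in\mathcal A}\nu(\gamma)$. Finally, Lemma \ref{product} for the edge $y^\bullet y^\circ$ gives $M(x^\bullet,y^\circ)\,u(y)\le M(x^\bullet,x^\circ)\le1$.
\end{proof}

\begin{example}
Take paths in $\Z^d$ with a finite set of steps and translation-invariant weights, such that each step raises a fixed linear form by one. The model of \cite{DFG} is of this type, with or without a displaced endpoint. Suppose that all lattice paths from $x$ to $y$ lie in the graph, that they have $T$ steps, and that $\rho\le\eps\le\frac12$ on them. Then $\kappa\ge e^{-3\eps}$ on these paths.

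The steps of a single free path from $x$ to $y$ are exchangeable. By Hoeffding's inequality for sampling without replacement \cite{Ho}, this path strays by more than $\delta T$ from the segment $[x,y]$ with probability at most $CTe^{-c\delta^2T}$. Here the constants also depend on the steps. By Theorem \ref{tangent}, the probability that some path of the configuration goes through $x$ and $y$, and strays by more than $\delta T$ in between, is at most
\[
CT\,e^{(3\eps-c\delta^2)T}.
\]
So, for any starting and ending points, the paths are straight up to a relative error $O(\sqrt\eps)$ where the density is at most $\eps$. In particular, a displaced path cannot have a macroscopic corner at a point near which the density is uniformly small.
\end{example}

\section{Conclusion}\label{conclusec}

\subsection{Summary and discussion}

We have shown that uniform dimers freeze on macroscopic regions along the edges of the three-dimensional Aztec octahedron and pyramid, and at corners of an octahedron in every dimension. As in the tangent method, the argument sets the entropy of a single path against a boundary one-point function. The difference is that this function never has to be computed. Switching takes over the role of height monotonicity, and an entropy inequality takes over that of the exact solution.

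\subsection{Open questions}

We have not located the arctic surface, nor shown that the whole frozen region has a deterministic limit. The constant $\eta$ given by our proof is small.

Freezing along edges relies on the inequality $0.47>\frac23\log2$, which is specific to $d=3$. In higher dimensions we obtain only corners.

Finally, reflection symmetry is used in an essential way in Theorem \ref{maxprinciple}. A substitute for that bound is what our method needs in order to reach asymmetric domains, and in particular the three-dimensional version of the model of \cite{DFG} with an arbitrary distribution of starting points.

\begin{thebibliography}{KOS06}

\bibitem[Ag20]{Ag1} A. Aggarwal, \emph{Arctic boundaries of the ice model on three-bundle domains}, Invent. Math. 220 (2020), 611--671.

\bibitem[Ag23]{Ag2} A. Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023), 881--1012.

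\bibitem[AE26]{SixV} \emph{Arctic edge fluctuations of the domain-wall six-vertex model}, preprint, arXiv:2612.09921.

\bibitem[Br73]{Br} L. M. Bregman, \emph{Some properties of nonnegative matrices and their permanents}, Soviet Math. Dokl. 14 (1973), 945--949.

\bibitem[Ca26]{Ca} B. Canals, \emph{Boundary-sculpted arctic surface in the cubic ice model}, arXiv:2602.24051.

\bibitem[CSW23]{CSW} N. Chandgotia, S. Sheffield and C. Wolfram, \emph{Large deviations for the 3D dimer model}, arXiv:2304.08468.

\bibitem[CEP96]{CEP} H. Cohn, N. Elkies and J. Propp, \emph{Local statistics for random domino tilings of the Aztec diamond}, Duke Math. J. 85 (1996), 117--166.

\bibitem[CKP01]{CKP} H. Cohn, R. Kenyon and J. Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001), 297--346.

\bibitem[CS16]{CS} F. Colomo and A. Sportiello, \emph{Arctic curves of the six-vertex model on generic domains: the Tangent Method}, J. Stat. Phys. 164 (2016), 1488--1523.

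\bibitem[DFG18]{DFG} P. Di Francesco and E. Guitter, \emph{Arctic curves for paths with arbitrary starting points: a Tangent Method approach}, J. Phys. A 51 (2018), 355201, arXiv:1803.11463.

\bibitem[Gu11]{Gu} L. Gurvits, \emph{Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation}, arXiv:1106.2844.

\bibitem[HL72]{HL} O. J. Heilmann and E. H. Lieb, \emph{Theory of monomer-dimer systems}, Comm. Math. Phys. 25 (1972), 190--232.

\bibitem[Ho63]{Ho} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963), 13--30.

\bibitem[Hu26]{Hu} J. Huang, \emph{Height fluctuation for lozenge tilings of polygons}, arXiv:2609.04789.

\bibitem[JSV04]{JSV} M. Jerrum, A. Sinclair and E. Vigoda, \emph{A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries}, J. ACM 51 (2004), 671--697.

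\bibitem[JPS98]{JPS} W. Jockusch, J. Propp and P. Shor, \emph{Random domino tilings and the arctic circle theorem}, arXiv:math/9801068.

\bibitem[KRS96]{KRS} C. Kenyon, D. Randall and A. Sinclair, \emph{Approximating the number of monomer-dimer coverings of a lattice}, J. Stat. Phys. 83 (1996), 637--659.

\bibitem[KO07]{KO} R. Kenyon and A. Okounkov, \emph{Limit shapes and the complex Burgers equation}, Acta Math. 199 (2007), 263--302.

\bibitem[KOS06]{KOS} R. Kenyon, A. Okounkov and S. Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006), 1019--1056.

\bibitem[KW25]{KW} R. Kenyon and C. Wolfram, \emph{The multinomial dimer model}, preprint (2025).

\bibitem[Sc98]{Sch} A. Schrijver, \emph{Counting 1-factors in regular bipartite graphs}, J. Combin. Theory Ser. B 72 (1998), 122--135.

\end{thebibliography}

\end{document}
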